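\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cR}{\mathcal R}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\dist}{\mathrm{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Higher cohomology of Bernoulli shifts]{Bounded homotopies and higher cohomology of Bernoulli shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a class of lattices in semisimple groups of rank $r$ that contains all cocompact lattices and $\SL_{r+1}(\Z)$. Using chain homotopies with bounded coefficients, we prove that in degrees less than $r$ the orbit equivalence relation of a Bernoulli shift has the same cohomology as the lattice. This solves, for these groups and degrees, a problem of Popa.
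\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite product of groups $\mathbf G_i(F_i)$, where $F_i$ is a local field and $\mathbf G_i$ is a simply connected, almost simple, isotropic algebraic group over $F_i$. Let $r$ be the sum of the $F_i$-ranks, and assume that $r\geq 2$. Let $X$ be the product of the associated symmetric spaces and Bruhat-Tits buildings. Fix a point $o\in X$, special in each building factor, and let $K$ be its stabilizer. We say that a unitary representation of $G$ \emph{decays exponentially} if there are $C,a>0$ such that
\begin{equation}\label{E:decay}
|\langle u,gv\rangle|\leq Ce^{-a\,\dist(o,go)}\|u\|\,\|v\|
\end{equation}
for all $g\in G$ and all $K$-fixed vectors $u,v$. Throughout the paper $\Gamma$ is a lattice in $G$ such that either $\Gamma\backslash G$ is compact or $L^2_0(\Gamma\backslash G)$ decays exponentially. Every lattice qualifies if $G$ has one factor and the characteristic is not $2$ \cite{Oh}, and every irreducible lattice qualifies if all $F_i$ are archimedean \cite{KM}. Let $B=B_0^\Gamma$ be the Bernoulli shift over a non-trivial standard probability space $B_0$, and let $\cR$ be its orbit equivalence relation. Let $A$ be an abelian Lie group with countably many components, for example a countable group or the circle $\T=\R/\Z$. Let $L(B,A)$ be the $\Gamma$-module of measurable maps $B\to A$, up to null sets. The Feldman-Moore cohomology \cite{FM} of $\cR$ is $H^k(\cR,A)=H^k(\Gamma,L(B,A))$. We prove (Theorem \ref{T:main}) that the inclusion of constants induces an isomorphism
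\begin{equation}\label{E:main}
H^k(\Gamma,A)\cong H^k(\cR,A)\qquad\text{for all } k<r,
\end{equation}
and an injection for $k=r$. In general the latter is not onto (Proposition \ref{P:sharp}).

In degree one, results of this kind are due to Popa and Sasyk \cite{PS} and belong to Popa's theory of cocycle superrigidity \cite{Po1}, \cite{Po2}. Degree two is of special interest, since $H^2(\cR,\T)$ classifies the von Neumann algebras with a Cartan subalgebra giving rise to $\cR$. Popa posed the problem of computing the higher cohomology of Bernoulli shifts and of comparing it with that of the group, see \cite[Section 6]{Po1} and \cite{Io}. Jiang \cite{Ji} showed that property (T) does not force the two to agree in degree two. As far as we know, the only earlier computations of $H^k(\cR,\T)$ with $k\geq2$ are vanishing results that hold for reasons of dimension, as for hyperfinite or treeable relations. By contrast, \eqref{E:main} gives $H^2(\cR,\T)=\Z/2$ for every Bernoulli shift of $\SL_n(\Z)$ with $n\geq 5$. It does not reach $H^2$ for $\SL_3(\Z)$.

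The proof starts from an idea of Bestvina and Savin \cite{BS}, who turn geodesic cones in an affine building into a chain contraction with controlled supports and coefficients by means of Lipschitz simplicial approximation. We aim the geodesics at chambers at infinity and stop after a finite time. Let $Y$ be the nerve of a uniform cover of $X$ by balls, and let $f\geq0$ be a function on the simplices of $Y$. For $j<r$ we construct homomorphisms $T:C_j(Y)\to C_j(Y)$ and $h:C_j(Y)\to C_{j+1}(Y)$ of integral chains, written $T(\sigma)=\sum T(\sigma,\tau)\tau$ and $h(\sigma)=\sum h(\sigma,\tau)\tau$, such that:
\begin{enumerate}
\item $T$ is a chain map and $\partial h+h\partial=1-T$.
\item the coefficients of $T$ and $h$ are at most $R$ in absolute value, and they vanish if $\tau$ is at distance more than $R$ from $\sigma$.
\item $\sum_\tau|T(\sigma,\tau)|f(\tau)\leq Mf(\sigma)$.
\end{enumerate}
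Here the constant $R$ and the positive operator $M$ do not depend on $f$. If $f$ is the indicator function of a set, then (3) and integrality imply that $T(\sigma)$ misses this set whenever $Mf(\sigma)<1$. This lets us shrink small measurable cocycles to zero. Popa's malleable deformation then reduces \eqref{E:main} to the case of small cocycles.

The device of attaching a random chamber at infinity to each simplex is due to Leuzinger and Young \cite{LY}, who used it to fill cycles in lattices. The triviality of small cocycles is a measurable relative of the cosystolic bounds of \cite{KKL} and \cite{EK} for finite quotients of very thick buildings. Vanishing below the rank with coefficients in $L^p$, $1\leq p<\infty$, is proved in \cite{BBBS}. Our coefficient modules are not vector spaces in general and satisfy no integrability condition, and we do not use these results.

\section{Measurable nerves}

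The space $X$ is a proper $CAT(0)$ space on which $G$ acts properly and cocompactly. The letter $C$ stands for constants depending only on $G$ and $\Gamma$. Let $\Omega=\R^\Gamma$ with the product of standard Gaussian measures. Every Bernoulli shift with non-atomic base is isomorphic to $\Omega$. Let $W$ be a copy of $\Omega$, with an invariant null set removed so that $\Gamma$ acts freely. Since $\Gamma$ may have torsion and cusps, we work with a family of complexes parametrized by $W$.

Let $\Lambda\subset X$ be the preimage of a maximal $1$-separated subset of $\Gamma\backslash X$. It is locally finite and $1$-dense. Stabilizers of points of $\Lambda$ are finite, so the free action of $\Gamma$ on $W\times\Lambda$ has a Borel fundamental domain. Equivalently, there is an equivariant Borel map
\[
\ell:W\times\Lambda\to\Gamma .
\]
Join $(w,x)$ to $(w,y)$ if $0<\dist(x,y)\leq1$. This defines a locally finite Borel graph without loops on $\Gamma\backslash(W\times\Lambda)$. Such a graph has a maximal independent set which is Borel \cite[Section 4]{KST}. Thus we get an equivariant Borel family of sets $N_w\subset\Lambda$ that are $1$-separated and $2$-dense in $X$. The number of points of $N_w$ in a ball is bounded in terms of the radius.

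Let $Y_w$ be the nerve of the cover of $X$ by the open balls of radius $3$ centered in $N_w$. For a non-empty convex set $Q\subseteq X$, let $Y_w(Q)$ consist of the simplices whose balls have a common point in $Q$. Balls are convex, so $Y_w(Q)$ is contractible by the nerve theorem. In particular, $Y_w$ is contractible.

Each vertex of $Y_w$ lies in at most $n_0$ simplices, with $n_0$ independent of $w$. A Borel graph of bounded degree has a finite Borel coloring \cite[Section 4]{KST}. So we can color the vertices of $Y_w$ by $1,\ldots,n_1$, in an equivariant Borel way, such that adjacent vertices have different colors. We order the vertices of each simplex $\sigma$ by color, which orients $\sigma$, and we let $x_\sigma$ be the first vertex. The distance between $\sigma$ and $\tau$ means $\dist(x_\sigma,x_\tau)$. The \emph{type} of $\sigma$ is its set of colors. For $x\in X$, the points of $N_w$ within distance $2$ of $x$ span a simplex, and we let $p(x)$ be its first vertex. Note that $p$ sends every set of diameter less than $1$ into a simplex.

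Fix $D$ such that $Go$ is $(D-1)$-dense in $X$, and put
\[
U_\sigma=\{g\in G\mid \dist(go,x_\sigma)\leq D\}.
\]
The Haar measure of $U_\sigma$ lies between $1/C$ and $C$.

Let $\Theta$ be a standard probability space with a measure preserving action of $\Gamma$. Let $\tilde S$ be the set of triples $(w,\theta,\sigma)$, where $\sigma$ is a simplex of $Y_w$, with the measure that is counting measure in $\sigma$. The condition $\ell(w,x_\sigma)=1$ defines a fundamental domain. Hence $S=S(\Theta)=\Gamma\backslash\tilde S$ inherits a measure $m$, and any measurable choice made on the fundamental domain extends equivariantly. We view functions on $S$ as invariant functions on $\tilde S$, and usually omit $w$ and $\theta$ from the notation. Let $Z=\Gamma\backslash(W\times\Theta\times G)$. For non-negative invariant functions $\varphi$ of pairs, integration over the quotient of the space of pairs in two ways gives
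\begin{equation}\label{E:unfold}
\begin{aligned}
\int_S\sum_\tau\varphi(\sigma,\tau)\,dm(\sigma)&=\int_S\sum_\sigma\varphi(\sigma,\tau)\,dm(\tau),\\
\int_S\int_G\varphi(\sigma,g)\,dg\,dm(\sigma)&=\int_Z\sum_\sigma\varphi(\sigma,g).
\end{aligned}
\end{equation}
By the first formula and the Schur test, an invariant kernel satisfying the bounds in (2) defines an operator on $L^2(S)$ whose norm is bounded in terms of $R$. The second formula, applied to the indicator function of $g\in U_\sigma$, shows that $m(S)<\infty$.

Let $C^k(S,A)$ be the group of measurable $A$-valued functions on the part of $S$ where $\dim\sigma=k$, up to null sets. The simplicial coboundary $d$ makes $C^*(S,A)$ a complex. A homogeneous cochain $z:\Gamma^{k+1}\to L(W\times\Theta,A)$ defines an element of $C^k(S,A)$ by
\[
\ell^*z(w,\theta,[x_0,\ldots,x_k])=z(\ell(w,x_0),\ldots,\ell(w,x_k))(w,\theta).
\]

\begin{lemma}\label{L:compare}
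The map $\ell^*$ induces an isomorphism from $H^k(\Gamma,L(W\times\Theta,A))$ to the $k$-th cohomology group of $C^*(S,A)$.
\end{lemma}

\begin{proof}
Define $C^*(\tilde S,A)$ in the same way as $C^*(S,A)$, which is its complex of invariants. The augmented chain complex of $Y_w$ has a contraction depending measurably on $w$. Indeed, all chains lie in one countable group, and at each step we can take the first filling in a fixed enumeration. Hence $C^*(\tilde S,A)$ is a resolution of $L(W\times\Theta,A)$. Its terms are coinduced modules, because $\tilde S$ has a fundamental domain. The formula for $\ell^*$, applied to cochains that need not be equivariant, is a map from the standard resolution to this one extending the identity. Such a map between acyclic resolutions induces an isomorphism on the cohomology of the invariants.
\end{proof}

\section{Lipschitz cones at infinity}

The boundary of $X$ is a spherical building $\Delta$ of dimension $r-1$. For $x\in X$ and $\xi\in\Delta$, let $e_t(x,\xi)$ be the point at distance $t$ from $x$ on the ray to $\xi$. As in any $CAT(0)$ space \cite[II.9]{BH},
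\begin{equation}\label{E:lip}
\dist(e_t(x,\xi),e_t(x',\xi'))\leq\dist(x,x')+t\,\angle(\xi,\xi').
\end{equation}
For chambers $c,c'$ of $\Delta$, let $[c,c']$ be the union of all minimal galleries from $c$ to $c'$. It is contained in an apartment.

Suppose that a chamber $c_\sigma$ is given for every simplex $\sigma$ of $Y_w$ of dimension less than $r$. Define subcomplexes $\Sigma_\sigma\subset\Delta$ inductively. For a vertex let $\Sigma_\sigma=c_\sigma$. In general let $\Sigma_\sigma$ be the union of $[c_\sigma,c]$ over all chambers $c$ of all $\Sigma_\rho$, where $\rho$ is a proper face of $\sigma$. Then $\Sigma_\rho\subseteq\Sigma_\sigma$. The complex $\Sigma_\sigma$ has at most $C$ chambers, and it is a $G$-equivariant function of the tuple $(c_\rho)_{\rho\subseteq\sigma}$.

\begin{prop}\label{P:cone}
There is a constant $b$, and for every $t\geq2$ a constant $R$, such that for all $w$ and all chambers $c_\sigma$ there are $T$ and $h$ satisfying (1), (2) and the following.
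\begin{enumerate}[(i)]
\item $\sum_\tau|T(\sigma,\tau)|\leq t^b$.
\item If $T(\sigma,\tau)\neq0$ then $x_\tau$ is within distance $8$ of $e_t(x_\sigma,\Sigma_\sigma)$.
\item $T(\sigma)$ and $h(\sigma)$ are $\Gamma$-equivariant Borel functions of $w$, $\sigma$ and $(c_\rho)_{\rho\subseteq\sigma}$.
\end{enumerate}
\end{prop}

The rank enters through the next lemma, whose proof is the usual argument for the Solomon-Tits theorem \cite[Chapter 4]{AB}.

\begin{lemma}\label{L:conn}
The complex $\Sigma_\sigma$ is $(r-2)$-connected.
\end{lemma}

\begin{proof}
If $c$ is a chamber of $\Sigma_\sigma$, then every minimal gallery from $c_\sigma$ to $c$ lies in $\Sigma_\sigma$. List the chambers of $\Sigma_\sigma$ in order of their distance from $c_\sigma$. Suppose that a face $F$ of $c$ lies in an earlier chamber. Then $c$ is not the projection of $c_\sigma$ to $F$. By the gate property there is a minimal gallery from $c_\sigma$ to $c$ whose last two chambers contain $F$. Hence each $c\neq c_\sigma$ meets the union of the earlier chambers in a non-empty union of panels. So $\Sigma_\sigma$ is shellable, and has the homotopy type of a wedge of $(r-1)$-spheres.
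\end{proof}

\begin{proof}[Proof of Proposition \ref{P:cone}]
Let $Y'$ be the $(r-1)$-skeleton of $Y_w$, with standard Euclidean simplices. We first construct a piecewise linear map $\xi:Y'\to\Delta$ with $\xi(\sigma)\subseteq\Sigma_\sigma$, such that the pairs $(\Sigma_\sigma,\xi|_\sigma)$ belong, up to type preserving isomorphism of $\Sigma_\sigma$, to a fixed finite list. A vertex $\sigma$ goes to the barycenter of $c_\sigma$. Suppose that $\xi$ has been defined on the $(j-1)$-skeleton, where $j\leq r-1$. For a $j$-simplex $\sigma$ there are finitely many possibilities for $(\Sigma_\sigma,\xi|_{\partial\sigma})$. By Lemma \ref{L:conn} each of them has a piecewise linear extension over $\sigma$, and we fix one. In particular, $\xi$ is $C$-Lipschitz on every simplex.

Next define $\zeta:Y'\to X$ by iterated coning. It is the inclusion on vertices. If $y$ lies in the face of $\sigma$ opposite to $x_\sigma$, it maps the segment from $x_\sigma$ to $y$ at constant speed onto the geodesic from $x_\sigma$ to $\zeta(y)$. By convexity of the metric, $\zeta(\sigma)$ lies within distance $6$ of $x_\sigma$ and $\zeta$ is $C$-Lipschitz on $\sigma$. By \eqref{E:lip} the map
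\[
\psi(y)=e_t(\zeta(y),\xi(y))
\]
is $Ct$-Lipschitz on every simplex.

Subdivide $Y'$ barycentrically $O(\log t)$ times, the number depending only on $t$, so that the image of every small simplex under $\psi$ has diameter less than $1$. Then $p\circ\psi$, restricted to the vertices, defines a simplicial map from the subdivision to $Y_w$. Let $T$ be the subdivision operator followed by the induced chain map. One subdivision cuts a simplex into at most $r!$ pieces, which gives (i). For $y\in\sigma$ the point $p(\psi(y))$ is within $2+6$ of $e_t(x_\sigma,\xi(y))$, which gives (ii).

Let $Q_\sigma$ be the open ball about $x_\sigma$ of radius $t+7+6\dim\sigma$. The complex $Y_w(Q_\sigma)$ contains $\sigma$, the support of $T(\sigma)$, and $Y_w(Q_\rho)$ for all faces $\rho$ of $\sigma$. Since it is contractible, we can define $h(\sigma)$ inductively as a filling in $Y_w(Q_\sigma)$ of the reduced cycle $\sigma-T(\sigma)-h(\partial\sigma)$. We take a filling of least $\ell^1$-norm. For a fixed $t$ there are, by induction, finitely many possibilities for the complex and the cycle up to isomorphism. This gives (1) and (2).

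Every choice above is made from a finite set, and the choices for $\sigma$ involve only $w$, $\sigma$ and $(c_\rho)_{\rho\subseteq\sigma}$. We make them in a Borel way on the fundamental domain and extend by $\Gamma$. This gives (iii).
\end{proof}

\section{Random chambers}

The group $K$ is transitive on the chambers of $\Delta$. Let $\nu$ be the $K$-invariant probability measure on the space of chambers. The density of $g\nu$ with respect to $\nu$ is uniformly bounded for $g$ in a compact set. Let $\nu_\sigma$ be the average of $g\nu$ over $g\in U_\sigma$. Then
\begin{equation}\label{E:harnack}
\nu_\rho\leq C\,g\nu\qquad\text{for all }\rho\subseteq\sigma\text{ and }g\in U_\sigma.
\end{equation}

Fix a chamber $c_0$ and $t\geq2$. By \eqref{E:lip}, a maximal $1$-separated subset of $e_t(o,c_0)$ has at most $Ct^{r}$ points. So there are at most $Ct^r$ elements $g_i\in G$ such that $\dist(o,g_io)\geq t-D$ and every point of $e_t(o,c_0)$ is within $D$ of some $g_io$. For a function $f$ on the simplices of $Y_w$, let $\hat f(g)$ be the sum of $f(\tau)$ over all $\tau$ with $\dist(x_\tau,go)\leq 2D+8$. This is a right $K$-invariant function on $G$. Define
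\[
Mf(\sigma)=C_0t^b\sum_i\int_{U_\sigma}\int_K\hat f(g\kappa g_i)\,d\kappa\,dg,
\]
where $K$ has volume one and $C_0$ is a constant, independent of $t$, large enough for the next proposition. The operator $M$ depends equivariantly on $w$, so it also acts on functions on $S(\Theta)$.

\begin{prop}\label{P:select}
Let $t\geq2$ and let $R$ be as in Proposition \ref{P:cone}.
\begin{enumerate}[(a)]
\item There are maps $\bar T,\bar h$ of real chains, depending measurably and equivariantly on $w$, that satisfy (1), (2), and (3) for all $f\geq0$.
\item For every $\Theta$ and every bounded measurable $f\geq0$ on $S(\Theta)$ there are maps $T,h$ of integral chains, depending measurably and equivariantly on $(w,\theta)$, that satisfy (1), (2), and (3) for this $f$, almost everywhere.
\end{enumerate}
\end{prop}

\begin{proof}
For a chamber $c$, let $\lambda_\sigma(c)$ be the sum of $f(\tau)$ over all $\tau$ with $x_\tau$ within distance $8$ of $e_t(x_\sigma,c)$. Let $\Phi_\sigma$ be the sum of $\lambda_\sigma(c)$ over the chambers of $\Sigma_\sigma$. By Proposition \ref{P:cone},
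\begin{equation}\label{E:Phi}
\sum_\tau|T(\sigma,\tau)|f(\tau)\leq t^b\Phi_\sigma.
\end{equation}

Let the chambers $c_\rho$ be independent, with laws $\nu_\rho$. We estimate the expectation of $\Phi_\sigma$. Fix $g\in U_\sigma$. By \eqref{E:harnack}, at the cost of a constant factor we may replace the laws of all $c_\rho$, $\rho\subseteq\sigma$, by $g\nu$. Then the law of $\Sigma_\sigma$ is invariant under $gKg^{-1}$. The expectation of the counting measure on the chambers of $\Sigma_\sigma$ is therefore a $gKg^{-1}$-invariant measure of mass at most $C$, and so it is at most $C\,g\nu$. By \eqref{E:lip}, every point of $e_t(x_\sigma,g\kappa c_0)$ is within $D$ of $g\kappa\, e_t(o,c_0)$, hence within $2D$ of some $g\kappa g_io$. Thus
\[
\mathbb E\,\Phi_\sigma\leq C\int_K\lambda_\sigma(g\kappa c_0)\,d\kappa\leq C\sum_i\int_K\hat f(g\kappa g_i)\,d\kappa .
\]
Averaging over $g\in U_\sigma$ we obtain
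\begin{equation}\label{E:mean}
t^b\,\mathbb E\,\Phi_\sigma\leq (C/C_0)\,Mf(\sigma).
\end{equation}
Part (a) follows, with $\bar T$ and $\bar h$ the expectations of $T$ and $h$.

For (b) we use the method of conditional expectations. List the types as $J_1,J_2,\ldots$, and fix the chambers one type at a time. Let $\Phi_\sigma^{j}$ be the expectation of $\Phi_\sigma$ after the chambers $c_\rho$ with $\rho$ of types $J_1,\ldots,J_j$ have been fixed. If $\sigma$ has no face of type $J_j$, then $\Phi^j_\sigma=\Phi^{j-1}_\sigma$. Otherwise it has exactly one such face $\rho$, and $\Phi_\sigma^j$ is a function of $c_\rho$ with mean $\Phi_\sigma^{j-1}$. By Markov's inequality, the set of $c_\rho$ such that
\[
\Phi_\sigma^j\leq 2n_0\Phi_\sigma^{j-1}\qquad\text{for all }\sigma\supseteq\rho\text{ of dimension less than } r
\]
has $\nu_\rho$-measure at least $1/2$. Select $c_\rho$ in this set, measurably in $(w,\theta,\rho)$ \cite[18.1]{Ke} and equivariantly. After the last step $\Phi_\sigma\leq(2n_0)^{2^r}\,\mathbb E\,\Phi_\sigma$ for all $\sigma$. Now (3) follows from \eqref{E:Phi} and \eqref{E:mean}.
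\end{proof}

From now on $S=S(\Omega^2)$, and $\|\cdot\|$ is the $L^2$-norm.

\begin{lemma}\label{L:decay}
There is a function $\eta(t)$, tending to $0$ as $t\to\infty$, with the following properties.
\begin{enumerate}[(a)]
\item For every $w$, the norm of $M$ on square summable functions on the simplices of $Y_w$ is at most $\eta(t)$.
\item For every measurable $E\subseteq S$ and every $f\geq0$ in $L^2(S)$,
\[
\|1_E\,Mf\|\leq\big(\eta(t)+Ct^{b+r}m(E)^{1/2}\big)\|f\|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f,f_1\geq0$. We regard $\hat f$ and $\hat f_1$ as functions on $G$ in case (a) and on $Z$ in case (b). In both cases $G$ acts by right translations. The sum defining $\hat f(g)$ has boundedly many terms, and each $\tau$ occurs for a set of $g$ of bounded measure. Interchanging sums and integrals, by \eqref{E:unfold} in case (b), we get $\|\hat f\|\leq C\|f\|$ and $\|\hat f\|_1\leq C\|f\|_1$. In the same way, since $\hat f_1$ is $K$-invariant,
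\begin{equation}\label{E:pair}
\langle f_1,Mf\rangle\leq C_0t^b\sum_i\langle\hat f_1,g_i\hat f\rangle.
\end{equation}
Every multiple of $L^2(G)$ satisfies \eqref{E:decay}. Indeed, its matrix coefficients at $K$-fixed unit vectors are bounded by Harish-Chandra's function $\Xi$ \cite{CHH}, which decays exponentially. This proves (a), with $\eta(t)=Ct^{b+r}e^{-at}$.

For (b) write $\hat f=f'+f''$, where $f'\in L^2(\Gamma\backslash G)$ is the integral of $\hat f$ over $W\times\Omega^2$, and similarly for $\hat f_1$. Since $W\times\Omega^2$ is a Bernoulli shift, $L^2_0(W\times\Omega^2)$ embeds in a multiple of $\ell^2(\Gamma)$. The function $f''$ lies in the induced representation, which embeds in a multiple of $L^2(G)$. So \eqref{E:decay} applies to $f_1''$ and $f''$.

If $L_0^2(\Gamma\backslash G)$ decays exponentially, then \eqref{E:decay} also applies to $f_1'$ and $f'$ after we subtract their means, which are at most $C\|f_1\|_1$ and $C\|f\|_1$. If $\Gamma$ is cocompact, then $0\leq f'\leq C\|f\|_1$ everywhere, and likewise for $f_1'$. To see this, take $g$ in a fixed compact set. Then $f'(g)$ is at most the integral of $f$ over the triples $(w,\theta,\tau)$ with $x_\tau$ in a fixed compact set, and each $\Gamma$-orbit contains boundedly many such triples. In either case \eqref{E:pair} gives, for some $a>0$,
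\[
\langle f_1,Mf\rangle\leq Ct^{b+r}\big(e^{-at}\|f_1\|\,\|f\|+\|f_1\|_1\|f\|_1\big).
\]
Take $f_1$ supported in $E$, and use $\|f_1\|_1\leq m(E)^{1/2}\|f_1\|$ and $\|f\|_1\leq C\|f\|$.
\end{proof}

\section{Small cocycles}

Let $\iota(x,y)=(x,-y)$. This is a measure preserving involution of $\Omega^2$ commuting with $\Gamma$, so it acts on $S$. A cochain $\alpha$ is \emph{odd} if $\alpha\circ\iota=-\alpha$. We write $T^*\alpha=\alpha\circ T$ and $h^*\alpha=\alpha\circ h$. Cochains of degree $-1$ are zero. By (1),
\begin{equation}\label{E:homotopy}
\alpha-T^*\alpha=dh^*\alpha+h^*d\alpha\qquad\text{in degrees }k<r.
\end{equation}

\begin{lemma}\label{L:real}
Let $k<r$ and let $v\in C^k(S,\R)$ be odd and square integrable. Then there is an odd $u\in C^{k-1}(S,\R)$ such that $\|u\|\leq C\|v\|$ and $\|v-du\|\leq C\|dv\|$.
\end{lemma}

\begin{proof}
Fix $t$ with $\eta(t)\leq1/2$, and take $\bar T,\bar h$ from Proposition \ref{P:select}(a). They depend only on $w$, so $\bar T^*$ and $\bar h^*$ preserve oddness. An odd cochain $v$ is an equivariant function of $(w,\sigma)$ with values in $L^2_0(\Omega^2)$. Embed this representation isometrically in a sum of copies of $\ell^2(\Gamma)$, and let $v_j(w,\sigma)$ be the value of the $j$-th component at the identity. By equivariance,
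\[
\|v\|^2=\sum_j\int_W\sum_\sigma|v_j(w,\sigma)|^2\,dw,
\]
and $(\bar T^*v)_j=\bar T^*v_j$. By (3) we have $|\bar T^*v_j|\leq M|v_j|$. Lemma \ref{L:decay}(a) now shows that $\bar T^*$ has norm at most $1/2$ on odd cochains of each degree less than $r$. So $1-\bar T^*$ is invertible in degrees $k-1$ and $k$, and the inverse commutes with $d$. Put $u=(1-\bar T^*)^{-1}\bar h^*v$. By \eqref{E:homotopy},
\[
v-du=(1-\bar T^*)^{-1}\bar h^*dv.
\]
Both estimates follow, since $\bar h^*$ is bounded by (2).
\end{proof}

Now let $A$ be either countable and discrete, or the circle $\T$. In the first case let $|x|=1$ for all non-zero $x\in A$, and $|0|=0$. In the second case let $|x|$ be the distance from $x$ to $0$. For $\alpha\in C^k(S,A)$, let $\|\alpha\|$ be the $L^2$-norm of $|\alpha|$. This defines a complete invariant metric on $C^k(S,A)$, and $d$ is continuous.

\begin{prop}\label{P:small}
There is $\epsilon>0$ such that, for $k<r$, every odd cocycle $\alpha\in C^k(S,A)$ with $\|\alpha\|\leq\epsilon$ is a coboundary.
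\end{prop}

\begin{proof}
It is enough to find $\epsilon$ and $R'$ such that for every such $\alpha$ there is an odd cochain $\beta$ with
\begin{equation}\label{E:half}
\|\beta\|\leq R'\|\alpha\|\quad\text{and}\quad\|\alpha-d\beta\|\leq\tfrac12\|\alpha\|.
\end{equation}
Indeed, we can then repeat the step with $\alpha-d\beta$, and the sum of the successive cochains $\beta$ converges to a primitive of $\alpha$.

Let $0<\delta\leq1/2$ be a constant to be specified below, and fix $t$ with $\eta(t)\leq\delta/2$. Let $f=|\alpha|$, extended by zero to the simplices of other dimensions, and let
\[
E=\{Mf\geq1/(r+1)\}.
\]
By Lemma \ref{L:decay}(b), $M$ is bounded on $L^2(S)$, so $m(E)^{1/2}\leq(r+1)\|M\|\epsilon$. Using the same lemma again, we can choose $\epsilon$, independent of $\alpha$, so that
\begin{equation}\label{E:small}
\|1_E\,Mf\|\leq\delta\|\alpha\|.
\end{equation}

The function $f$ is $\iota$-invariant. Apply Proposition \ref{P:select}(b) with $\Theta=\Omega^2/\iota$, and pull $T$ and $h$ back to $\Omega^2$. They are $\iota$-invariant, so $h^*\alpha$ is odd and
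\[
\alpha'=T^*\alpha=\alpha-dh^*\alpha
\]
is an odd cocycle. By (2), $\|h^*\alpha\|$ is at most $\|\alpha\|$ times a constant depending on $t$. By (3), $|\alpha'|\leq Mf$.

If $A$ is discrete, then $\alpha'$ vanishes outside $E$. Hence $\|\alpha'\|\leq\delta\|\alpha\|$ by \eqref{E:small}, and $\beta=h^*\alpha$ satisfies \eqref{E:half}.

If $A=\T$, lift $\alpha'$ to a real cochain $v$ with $|v|=|\alpha'|$. The lift is unique except where $\alpha'=1/2$. At such a point $(w,(x,y),\sigma)$, give $v$ the sign of the coordinate of $y$ indexed by $\ell(w,x_\sigma)$. Then $v$ is $\Gamma$-invariant and odd, and $dv$ takes integer values. If $dv(\tau)\neq0$, then one of the $k+2\leq r+1$ faces $\sigma$ of $\tau$ of codimension one satisfies
\[
Mf(\sigma)\geq|v(\sigma)|\geq\frac{|dv(\tau)|}{r+1}\geq\frac1{r+1}.
\]
This face lies in $E$, and $|dv(\tau)|\leq(r+1)(1_EMf)(\sigma)$. Therefore $\|dv\|\leq C\delta\|\alpha\|$. Lemma \ref{L:real} provides an odd $u$ with
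\[
\|u\|\leq C\|M\|\,\|\alpha\|\quad\text{and}\quad\|v-du\|\leq C\delta\|\alpha\|.
\]
The last constant $C$ does not depend on $\delta$ or $t$, and we choose $\delta$ so that $C\delta\leq1/2$. Let $\beta=h^*\alpha+(u\bmod\Z)$. Then $\alpha-d\beta$ is the reduction of $v-du$ modulo $\Z$, and \eqref{E:half} holds.
\end{proof}

\section{Feldman-Moore cohomology}

Let $A$ be an abelian Lie group with countably many components. Write $\bar L(B)=L(B,A)/A$ for the quotient by the constant functions.

\begin{thm}\label{T:main}
For every Bernoulli shift $B$ of $\Gamma$ we have $H^k(\Gamma,\bar L(B))=0$ for all $k<r$. Equivalently, the map $H^k(\Gamma,A)\to H^k(\cR,A)$ is bijective for $k<r$ and injective for $k=r$.
\end{thm}

We use Popa's deformation \cite{Po1} in its Gaussian form \cite{Fu}. For $s\in\R$ define $q_s:\Omega^2\to\Omega$ by
\[
q_s(x,y)=x\cos s+y\sin s.
\]
These maps are equivariant and measure preserving, and $q_0$ and $q_{\pi/2}$ are the two projections. We have $q_s\circ\iota=q_{-s}$. The rotation $O_{s'}=(q_{s'},q_{s'+\pi/2})$ is an automorphism of the $\Gamma$-space $\Omega^2$, and $q_s\circ O_{s'}=q_{s+s'}$. The next lemma takes the place of the weak mixing argument used in degree one.

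\begin{lemma}\label{L:descent}
Assume that $H^i(\Gamma,\bar L(\Omega))=0$ for all $i<k$. Then the following maps induce injections on $H^k(\Gamma,\cdot)$:
\begin{enumerate}[(a)]
\item the inclusion $\bar L(B)\to\bar L(B\times\Omega)$, for any Bernoulli shift $B$;
\item the map $q_{\pi/2}^*-q_0^*:\bar L(\Omega)\to\bar L(\Omega^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ be a Bernoulli shift or a point. Consider the complex
\[
0\to L(B,A)\to L(B\times\Omega,A)\to L(B\times\Omega^2,A)\to\cdots
\]
whose differential is the alternating sum of the maps omitting one $\Omega$-variable. It is exact. Indeed, by Fubini's theorem, fixing the first $\Omega$-variable of a cocycle at almost any value gives a primitive. The constants form an exact subcomplex, since there the differential is alternately the identity and zero. So the modules $V^j=\bar L(B\times\Omega^j)$ form an exact complex.

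Let $V_0^j$ be the kernel of $V^j\to V^{j+1}$. For $j\geq1$ we have $B\times\Omega^j\cong\Omega$, so $H^i(\Gamma,V^j)=0$ for $i<k$. The sequences $0\to V_0^j\to V^j\to V_0^{j+1}\to0$ and induction on $i$ give $H^i(\Gamma,V_0^j)=0$ for all $j\geq1$ and $i<k$. It follows that $H^k(\Gamma,V_0^j)\to H^k(\Gamma,V^j)$ is injective. Since $V_0^1\cong\bar L(B)$, the case $j=1$ is (a). If $B$ is a point, then $V^0=0$ and $V_0^2\cong\bar L(\Omega)$, so the case $j=2$ is (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
The two statements are equivalent by the long exact sequence. Surjections of Lie groups have Borel sections, so $L(B,A)/A$ is exact in $A$, and the first statement passes to extensions. Every $A$ is an iterated extension of countable groups and circles, for instance $0\to\Z\to\R\to\T\to0$. Hence we may assume that $A$ is countable or $A=\T$.

We argue by induction on $k<r$, so that Lemma \ref{L:descent} applies. By part (a) of the lemma it suffices to treat $B=\Omega$. Let $z$ be a homogeneous $k$-cocycle with values in $\bar L(\Omega)$. The difference $q_s^*-q_{s'}^*$ kills constants, so it defines a map of $\Gamma$-modules
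\[
D_{s,s'}:\bar L(\Omega)\to L(\Omega^2,A)\subset L(W\times\Omega^2,A).
\]
Thus $\alpha_s=\ell^*D_{s,-s}z$ is an odd cocycle in $C^k(S,A)$.

For each $\varphi\in L(\Omega,A)$, the function $\varphi\circ q_s-\varphi\circ q_{-s}$ tends to zero in measure as $s\to0$. This follows from Lusin's theorem, because the maps $q_s$ preserve the measure and converge pointwise to $q_0$. So for every fixed $(w,\sigma)$ the integral of $|\alpha_s|^2$ over $\Omega^2$ tends to zero. Since $|\alpha_s|\leq1$ and $m(S)<\infty$, dominated convergence gives $\|\alpha_s\|\to0$.

Take $s=\pi/(4n)$ with $n$ a large integer. By Proposition \ref{P:small} and Lemma \ref{L:compare}, the map $D_{s,-s}$ kills the class of $z$. Composing with rotations, we see that $D_{s'+2s,s'}$ kills it for every $s'$. The sum of these maps over $s'=0,2s,\ldots,2(n-1)s$ is $D_{\pi/2,0}$. Hence the class of $z$ is in the kernel of the composite
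\[
H^k(\Gamma,\bar L(\Omega))\to H^k(\Gamma,\bar L(\Omega^2))\to H^k(\Gamma,\bar L(W\times\Omega^2)),
\]
where the first map is induced by $q_{\pi/2}^*-q_0^*$. Both maps are injective by Lemma \ref{L:descent}, so the class is zero.
\end{proof}

The range of degrees cannot be extended in general.

\begin{prop}\label{P:sharp}
Let $\Gamma$ be a product of $r$ torsion-free cocompact lattices in $\SL_2(\mathbb Q_p)$, and let $A=\Z/2$. There is a Bernoulli shift for which $H^r(\Gamma,A)\to H^r(\cR,A)$ is not surjective.
\end{prop}

\begin{proof}
Here $X$ is a product of $r$ trees, on which $\Gamma$ acts freely. The space $B=C^r(X,A)$ of cubical cochains, with its Haar measure, is a Bernoulli shift. The cohomology of $\cR$ is computed by the equivariant measurable maps $B\to C^*(X,A)$, and the identity of $B$ is an $r$-cocycle. Suppose that its class comes from $H^r(\Gamma,A)$. Then $d\beta(\omega)=\omega+\omega_0$ for an equivariant measurable $\beta$ and a $\Gamma$-invariant $\omega_0\in B$. Replacing $\beta(\omega)$ by $\beta(\omega+\omega_0)$, we may assume that $\omega_0=0$.

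Given $\delta>0$, approximate $\beta$ by an equivariant $\beta'$ whose value on a cell depends only on the values of $\omega$ within a bounded distance, and such that $d\beta'(\omega)$ and $\omega$ differ on each cube with probability at most $\delta$. Free groups are residually finite, so the rule $\beta'$ can be applied on a finite quotient $X'$ of $X$ that is a product of graphs of arbitrarily large girth. Let $n$ be the number of $r$-cubes of $X'$. By Markov's inequality, at least half of the $r$-cochains of $X'$ differ from a coboundary on at most $2\delta n$ cubes. Hence
\[
|H^r(X',A)|\leq2\sum_{i\leq2\delta n}\binom ni.
\]
On the other hand, the graphs have valence at least $3$, so $\dim H^r(X',A)\geq3^{-r}n$ by the K\"unneth formula. This is impossible for small $\delta$ and large $n$.
\end{proof}

\begin{cor}
Let $n\geq5$ and let $\cR$ be the orbit equivalence relation of a Bernoulli shift of $\SL_n(\Z)$. Then $H^2(\cR,\T)\cong\Z/2$. Up to isomorphism, there are exactly two pairs consisting of a von Neumann algebra and a Cartan subalgebra whose associated relation is isomorphic to $\cR$.
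\end{cor}

\begin{proof}
We have $H_2(\SL_n(\Z),\Z)\cong\Z/2$ by \cite[\S5 and \S10]{Mi}, so $H^2(\SL_n(\Z),\T)\cong\Z/2$. Theorem \ref{T:main} applies with $r=n-1$. By \cite{FM}, the pairs in question correspond to the orbits of the automorphism group of $\cR$ on $H^2(\cR,\T)$. This action is by group automorphisms, so it fixes both elements.
\end{proof}

\end{document}
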